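\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\chara}{char}

\title{Homology of local systems on complex line arrangement complements}
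\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a complex line arrangement which is not a pencil, together with a complex rank-one local system having nontrivial monodromy around every line. We prove that the first twisted Betti number is at most $\sum (\mult(p)-2)/(\mult(p)-1)$, where $p$ runs over the resonant points of any one line. This sharpens a bound of Xie and Yu and removes their assumption that the arrangement is real. Equality holds for the $A_3$, Ceva and Hesse arrangements. The proof rests on a trace inequality, obtained from the Hodge index theorem on a Kummer cover. We also show that this Betti number never exceeds $7$. Both bounds extend to local systems of infinite order in positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{section: introduction}

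How much of the topology of an arrangement complement can be read from the intersection lattice is an old question. The cohomology ring can, by Orlik and Solomon \cite{OS}, while the fundamental group cannot, by Rybnikov \cite{Ryb}. Homology with coefficients in a rank-one local system lies between these two invariants, and it includes the monodromy eigenspaces of the Milnor fiber as a special case.

To fix notation, let $\calA$ be a line arrangement in $\CC\PP^2$ with complement $M(\calA)$, and let $L_2(\calA)$ be its set of intersection points. For $p\in L_2(\calA)$ we write $\calA_p$ for the set of lines of $\calA$ through $p$, and $\mult(p)=\#\calA_p$. A rank-one local system $\LL$ on $M(\calA)$ over a field $\KK$ is given by its monodromy map $m\colon\calA\to\KK^\times$, which is subject only to $\prod_{l\in\calA}m(l)=1$. We put $h_1(M(\calA),\LL)=\dim_\KK H_1(M(\calA),\LL)$. The \textbf{resonant} points of $\LL$ are the points $p$ with $\mult(p)\geq3$ and $\prod_{l\in\calA_p}m(l)=1$. We are concerned with the following question.

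\begin{ques}
Suppose that $m(l)\neq1$ for all $l\in\calA$. Let $l_0\in\calA$, and let $R_0$ be the set of resonant points on $l_0$. How large can $h_1(M(\calA),\LL)$ be in terms of $R_0$?
\end{ques}

For $\KK=\CC$, the method of Cohen, Dimca and Orlik \cite[Theorem 13]{CDO} gives
\begin{equation}\label{eqn: CDO}
h_1(M(\calA),\LL)\leq\sum_{p\in R_0}(\mult(p)-2)
\end{equation}
for every line arrangement; see \cite[Theorem 1.2]{XY}. More is known when the lines are defined over $\RR$, since one can then compute with the chambers of the real figure, as in the work of Yoshinaga \cite{Yos13}. In this way Xie and Yu found a bound which does not involve the multiplicities.

\begin{thm}[{\cite[Theorem 1.3]{XY}}]\label{thm: XY}
Let $\calA$ be a complexified real line arrangement with $\#L_2(\calA)>1$, and let $\KK$ be any field. If $m(l)\neq1$ for all $l\in\calA$, then
\[
h_1(M(\calA),\LL)\leq\max(0,\#R_0-1).
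\]
\end{thm}

Its proof orders the real intersection points by their height above $l_0$, and so does not apply to other arrangements. For arbitrary complex arrangements there are recent vanishing criteria of Xie \cite{Xie} and of Xie, Yu and Zheng \cite{XYZ}. The latter authors apply the Hodge index theorem to the class $\sqrt{-1}\,\alpha\wedge\overline{\alpha}$ of a holomorphic $1$-form $\alpha$ on a compactified Milnor fiber.

In this paper we use Hodge theory to bound the dimension. Our main result divides each term of \eqref{eqn: CDO} by $\mult(p)-1$, and it requires no real structure.

\begin{thm}\label{thm: main}
Let $\calA$ be any line arrangement in $\CC\PP^2$ with $\#L_2(\calA)>1$. Let $\LL$ be a rank-one $\KK$-local system on $M(\calA)$ with $m(l)\neq1$ for all $l\in\calA$. Assume that $\chara\KK=0$, or that some $m(l)$ is not a root of unity. Let $l_0\in\calA$, and let $R_0$ be the set of resonant points on $l_0$. Then
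\begin{equation}\label{eqn: main}
h_1(M(\calA),\LL)\leq\sum_{p\in R_0}\frac{\mult(p)-2}{\mult(p)-1}.
\end{equation}
In particular, $h_1(M(\calA),\LL)\leq\max(0,\#R_0-1)$.
\end{thm}

For instance, if all points of $R_0$ are triple points, the bound is $\#R_0/2$.

\begin{rmk}
Equality holds in \eqref{eqn: main} for the $A_3$, Hesse and Ceva arrangements, where $\#R_0=2,3,4$ respectively; see Example \ref{example: sharp}. The hypothesis on $m$ cannot be weakened to $m(l_0)\neq1$, even if the lines with $m(l)\neq 1$ are in general position; see Example \ref{example: icosahedral}.
\end{rmk}

Theorem \ref{thm: main} is most effective when some line has few resonant points. For the remaining arrangements, the same construction combined with an inequality of Hirzebruch gives a bound independent of $R_0$.

\begin{thm}\label{thm: seven}
Under the assumptions of Theorem \ref{thm: main}, we have $h_1(M(\calA),\LL)\leq7$.
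\end{thm}

\begin{rmk}
Two points are left open. First, unlike Theorem \ref{thm: XY}, our results do not cover all local systems of finite order in positive characteristic, although for a given $\calA$ only finitely many characteristics can be exceptional (Remark \ref{rmk: large characteristic}). Second, we do not claim that $7$ is optimal. The largest value known to us under these assumptions is $2$.
\end{rmk}

The idea of the proof is to attach to each resonant point $p$ a positive semidefinite operator $A_p$ on the twisted cohomology. Its rank is at most $\mult(p)-2$, and the operators along each line add up to the identity. The main step is the inequality
\[
(\tr A_p)^2+\tr(A_p^2)\leq\tr A_p .
\]
The use of the Hodge index theorem follows \cite{XYZ}. The new ingredient is to multiply a class, not by its own conjugate, but by the conjugate of a class pulled back from the pencil of lines through $p$. These products belong to a second nontrivial character, where the intersection form is definite, and there they can be compared with the exceptional curve over $p$. This is in the spirit of the classical proof of the Castelnuovo--Severi inequality.

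The paper is organized as follows. In \S\ref{section: preparation} we reduce to complex local systems of finite order and pass to a Kummer cover. The operators $A_p$ and the trace inequality are treated in \S\ref{section: trace}. Theorem \ref{thm: main} is proved in \S\ref{section: proof of main theorem}, and Theorem \ref{thm: seven} in \S\ref{section: many points}.

\section{Preparation on local systems and Kummer covers}\label{section: preparation}

Throughout the paper $\#L_2(\calA)>1$, and we write $M=M(\calA)$. The group $H_1(M,\ZZ)$ is generated by the meridians $\gamma_l$ $(l\in\calA)$, with the single relation $\sum_l\gamma_l=0$. We put $\gamma_p=\sum_{l\in\calA_p}\gamma_l$. A rank-one local system is the same as a character $\chi\colon H_1(M,\ZZ)\to\KK^\times$, and a point $p$ of multiplicity at least $3$ is resonant exactly when $\chi(\gamma_p)=1$. Write
\[
h^1(\chi)=\dim_\KK H^1(M,\KK_\chi)=\dim_\KK H^1(\pi_1(M),\KK_\chi).
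\]
The space $H_1(M,\LL)$ is dual to $H^1(M,\LL^\vee)$. Passing from $\LL$ to $\LL^\vee$ changes neither our hypotheses nor the resonant points. So it suffices to prove both theorems for $h^1(\chi)$.

\subsection{Reduction to complex characters of finite order}

We first deal with positive characteristic. The valuation argument below is of a known type; compare Delzant \cite{Del} for compact K\"ahler manifolds and Li--Liu \cite{LL} for quasi-projective varieties.

\begin{lem}\label{lem: lifting}
Suppose that $\chara\KK=c>0$ and that $\chi$ has infinite order. Then there is a character $\chi_0\colon H_1(M,\ZZ)\to\CC^\times$ with $\ker\chi_0\subset\ker\chi$ and $h^1(\chi_0)\geq h^1(\chi)$.
\end{lem}

\begin{proof}
If $h^1(\chi)=0$, any injective $\chi_0$ will do. So let $h^1(\chi)>0$. We may assume that $\KK$ is generated by the values of $\chi$. One of the $\chi(\gamma_l)$ is transcendental over the prime field, so there is a discrete valuation $v$ of $\KK$ with $v\circ\chi\neq0$. Let $Q_l$ be a linear form defining $l$. The morphism
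\[
\Phi=\prod_{l\in\calA}Q_l^{\,v(\chi(\gamma_l))}\colon M\longrightarrow\CC^\times
\]
induces $v\circ\chi$ on fundamental groups. It factors through a surjective morphism $M\to S$ onto a smooth affine curve, with connected general fiber.

Choose finitely many points $s_1,\dots,s_b\in S$ such that $M\to S$ is a locally trivial fibration over their complement $S^\circ$, and let $M^\circ$ be the preimage of $S^\circ$. The map $\pi_1(M^\circ)\to\pi_1(M)$ is surjective, and its kernel is normally generated by the meridians of the components of the fibers over the $s_j$. Hence the image $\Pi\subset\pi_1(M)$ of the fundamental group of a general fiber is a finitely generated normal subgroup. Moreover, $\Gamma=\pi_1(M)/\Pi$ is obtained from $\pi_1(S^\circ)$ by imposing the relations $\delta_j^{e_j}=1$. Here $\delta_j$ is a loop around $s_j$, and $e_j$ is the greatest common divisor of the multiplicities in the fiber over $s_j$. Since $S$ is not compact,
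\[
\Gamma\simeq F_t*\ZZ/e_1*\cdots*\ZZ/e_b,
\]
where $F_t$ is a free group of rank $t$. As $v\circ\chi$ is nonzero and vanishes on $\Pi$, we have $t\geq1$.

We claim that $\chi$ and all classes in $H^1(\pi_1(M),\KK_\chi)$ come from $\Gamma$. A cocycle $\beta$ representing a nonzero class defines an action $g(z)=\chi(g)z+\beta(g)$ of $\pi_1(M)$ on $\KK$ without a global fixed point. Take $g_0$ with $v(\chi(g_0))\neq0$. After changing $\beta$ by a coboundary we have $\beta(g_0)=0$. Since $\Pi$ is finitely generated and $v\circ\chi$ vanishes on it, $v\circ\beta$ is bounded below on $\Pi$. On the other hand,
\[
\beta(g_0^{\,i}gg_0^{-i})=\chi(g_0)^i\beta(g)\qquad(g\in\Pi,\ i\in\ZZ).
\]
Therefore $\beta$ vanishes on $\Pi$, so that $\Pi$ fixes $0$. The fixed locus of the normal subgroup $\Pi$ is stable under $\pi_1(M)$, hence it is not a single point. Thus $\Pi$ acts trivially, which proves the claim.

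For a nontrivial character $\theta$ of $\Gamma$ over any field, a cocycle is given by arbitrary values on the generators of $F_t$, together with a value on each $\delta_j$ which is annihilated by $1+\theta(\delta_j)+\cdots+\theta(\delta_j)^{e_j-1}$. So the first cohomology of $\Gamma$ with coefficients in $\theta$ has dimension
\begin{equation}\label{eqn: free product}
t-1+\#\{j\mid\theta(\delta_j)\neq1,\text{ or }e_j=0\text{ in the field}\}.
\end{equation}
Write $\Gamma^{\mathrm{ab}}=\ZZ^t\oplus B\oplus B'$, where $B$ is a finite $c$-group and $B'$ is finite of order prime to $c$. Choose a complex character $\chi_0$ of $\Gamma$ which embeds $\ZZ^t$ in $\RR_{>0}$, is injective on the $c$-part of each $\ZZ/e_j$, and has the same kernel as $\chi$ on $B'$. Since $\chi$ is trivial on $B$, we have $\ker\chi_0\subset\ker\chi$. Also $\chi_0(\delta_j)\neq1$ if and only if $\chi(\delta_j)\neq1$ or $c\mid e_j$. So \eqref{eqn: free product} takes the same value for $\chi_0$ and for $\chi$, and by the claim this value is $h^1(\chi)$. The lemma follows, because $H^1(\Gamma,\CC_{\chi_0})$ injects into $H^1(\pi_1(M),\CC_{\chi_0})$.
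\end{proof}

Next we need the structure theorem for cohomology jump loci, which goes back to Arapura \cite{Ara}. We use it in the following form.

\begin{lem}[{\cite[Theorem 1.1]{BW}}]\label{lem: jump loci}
For every integer $h$, the set of complex characters $\chi$ with $h^1(\chi)\geq h$ is a finite union of translates of algebraic subtori by characters of finite order.
\end{lem}

\begin{cor}\label{cor: reduction}
It suffices to prove Theorems \ref{thm: main} and \ref{thm: seven} for complex characters of finite order.
\end{cor}

\begin{proof}
Let $\chi$ satisfy the assumptions of Theorem \ref{thm: main}. There is a complex character $\chi_0$ with $\ker\chi_0\subset\ker\chi$ and $h^1(\chi_0)\geq h^1(\chi)$. In positive characteristic this is Lemma \ref{lem: lifting}. In characteristic zero, we embed the field generated by the values of $\chi$ in $\CC$.

Consider the complex characters which are nontrivial on every $\gamma_l$, and on every $\gamma_p$ with $\chi(\gamma_p)\neq1$. They form a Zariski open set containing $\chi_0$. Characters of finite order are Zariski dense in each of the translated subtori of Lemma \ref{lem: jump loci}. So this open set contains a character $\chi_1$ of finite order with $h^1(\chi_1)\geq h^1(\chi)$. Every resonant point of $\chi_1$ is resonant for $\chi$, so the bounds for $\chi_1$ imply those for $\chi$.
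\end{proof}

\subsection{Computing the first cohomology on a Kummer cover}\label{subsection: Kummer}

From now on $\chi$ is a complex character of finite order $N$ with $\chi(\gamma_l)\neq1$ for all $l$, and $R$ is its set of resonant points.

Let $P$ be the set of points of multiplicity at least $3$, and let $Y\to\CC\PP^2$ be the blow-up of $P$. We write $E_p$ for the exceptional curves, $\widetilde l$ for the strict transform of $l$, and $\Lambda$ for the pull-back of a general line. The complement of $M$ in $Y$ is a normal crossing divisor, and $\gamma_p$ is the meridian of $E_p$. We write $E_p^\circ$ for $E_p$ with its $\mult(p)$ crossing points removed.

Put $G=H_1(M,\ZZ/N)$, and regard $\chi$ as a character of $G$. Let $M'\to M$ be the covering with group $G$, and let $f\colon X\to Y$ be the normalization of $Y$ in $M'$. This is Hirzebruch's Kummer cover \cite{Hir83}, and $Y=X/G$.

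Each $p\in L_2(\calA)$ misses some line, so the elements $\gamma_l$ $(l\in\calA_p)$ are part of a basis of the free $\ZZ/N$-module $G$. Hence the two meridians at each crossing of $Y\setminus M$ generate a copy of $(\ZZ/N)^2$, and $f$ is given there by $(z_1,z_2)\mapsto(z_1^N,z_2^N)$. Thus $X$ is a smooth projective surface. The curves $f^{-1}(\widetilde l)$ and $f^{-1}(E_p)$ are smooth, have ramification index $N$, and are fixed pointwise by $\gamma_l$ and $\gamma_p$ respectively.

The following lemma identifies the twisted cohomology with an eigenspace on $X$.

\begin{lem}\label{lem: eigenspace}
The space
\[
V=\{u\in H^1(X,\CC)\mid g^*u=\chi(g)u\text{ for all }g\in G\}
\]
has dimension $h^1(\chi)$.
\end{lem}

\begin{proof}
The eigenspaces of $H^1(M',\CC)$ for $\chi$ and $\chi^{-1}$ are complex conjugate, and one of them is $H^1(M,\CC_\chi)$. So both have dimension $h^1(\chi)$. There is a $G$-equivariant exact sequence
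\[
0\longrightarrow H^1(X,\CC)\longrightarrow H^1(M',\CC)\longrightarrow\bigoplus_D\CC,
\]
where $D$ runs over the irreducible components of $X\setminus M'$ and $G$ permutes the summands.

Every $D$ is preserved by some $\gamma_l$. This is clear if $D$ lies over $\widetilde l$. If $D$ lies over $E_p$ and $l\in\calA_p$, then $D$ is a connected component of $f^{-1}(E_p)$ containing a fixed point of $\gamma_l$. Since $\chi(\gamma_l)\neq1$, the character $\chi$ does not occur in the last term of the sequence.
\end{proof}

For $p\in P$, projection from $p$ defines a morphism $\pr\colon Y\to E_p$. It is the identity on $E_p$, and its fibers have class $\Lambda-E_p$. The next lemma lifts it to $X$. Let $G_p\subset G$ be the subgroup generated by the $\gamma_l$ with $l\in\calA_p$.

\begin{lem}\label{lem: retraction}
Let $p\in P$ and $k=\mult(p)$, and let $C$ be a component of $f^{-1}(E_p)$.
\begin{enumerate}
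\item The stabilizer of $C$ is $G_p$, which has order $N^k$. The map $C\to E_p$ is a Galois cover with group $G_p/\langle\gamma_p\rangle$, unramified over $E_p^\circ$, and
\[
f^*E_p=N\sum_{g\in G/G_p}gC.
\]
\item There is a morphism $\phi\colon X\to C$ with $\phi|_C=\id$ such that
\[
\phi\circ\gamma_l=\gamma_l\circ\phi\quad(l\in\calA_p),\qquad
\phi\circ\gamma_l=\phi\quad(l\notin\calA_p).
\]
Moreover, $N^{k-1}\phi^*[\mathrm{pt}]=f^*(\Lambda-E_p)$ in $H^2(X,\CC)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ be a small ball around $p$. The components of $f^{-1}(E_p)$ correspond to those of $f^{-1}(U\cap M)$, and the image of $\pi_1(U\cap M)$ in $G$ is $G_p$. Together with the local description of $f$, this gives (1). It also shows that, over $E_p^\circ$, the curve $C$ is the covering with group $H_1(E_p^\circ,\ZZ/N)=G_p/\langle\gamma_p\rangle$.

The map $\pr\colon M\to E_p^\circ$ induces the homomorphism $G\to G_p/\langle\gamma_p\rangle$ which sends $\gamma_l$ to its class for $l\in\calA_p$ and to $0$ otherwise. So it lifts to an equivariant map $M'\to C$. This map extends to a morphism $\phi\colon X\to C$, because $X$ is normal and $C\to E_p$ is finite.

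The restriction $\phi|_C$ lies over the identity of $E_p$, so it is a deck transformation. Composing $\phi$ with its inverse, we get $\phi|_C=\id$, and equivariance is preserved since $G$ is abelian. The last formula follows by pulling back a point of $E_p$ along $f|_C\circ\phi=\pr\circ f$.
\end{proof}

\section{A trace inequality for resonant points}\label{section: trace}

In this section we construct the operators $A_p$ on $V$ and estimate their traces.

\subsection{Settings and convention}

We keep the notation of subsection \ref{subsection: Kummer}, and we identify divisors with their cohomology classes. For $w,w'\in H^2(X,\CC)$ we use the normalized bilinear product
\[
w\cdot w'=\frac1{\#G}\int_Xw\cup w'.
\]
With this convention, $f^*\colon H^2(Y,\CC)\to H^2(X,\CC)$ preserves intersection numbers.

On the first cohomology of a smooth projective variety, let $J$ act by $\sqrt{-1}$ on $H^{1,0}$ and by $-\sqrt{-1}$ on $H^{0,1}$. It commutes with pull-back by morphisms. A class is called \emph{pure} if it lies in one of these two summands. Since $G$ acts holomorphically, $V=V^{1,0}\oplus V^{0,1}$. For $u,v\in H^1(X,\CC)$ put
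\[
T(u,v)=Ju\cup\overline v\in H^2(X,\CC).
\]
If $u$ and $v$ are pure of the same type, then $T(u,v)$ has type $(1,1)$ and $\overline{T(u,v)}=T(v,u)$. If they are pure of different types, then $T(u,v)$ has type $(2,0)$ or $(0,2)$. Interchanging two factors of degree one changes the sign of a cup product, so
\begin{equation}\label{eqn: exchange}
T(u,v)\cdot T(u',v')=-\,T(u,v')\cdot T(u',v)
\end{equation}
for all $u,v,u',v'\in H^1(X,\CC)$.

For a divisor $D$ on $Y$, the formula
\[
\langle u,v\rangle_D=T(u,v)\cdot f^*D
\]
defines a Hermitian form on $V$ for which $V^{1,0}$ and $V^{0,1}$ are orthogonal. The form for $D=\Lambda$ is positive definite. Indeed, $f^*\Lambda$ is represented by the pull-back $\omega$ of the Fubini--Study form, and $\int_X\sqrt{-1}\,\alpha\wedge\overline\alpha\wedge\omega>0$ for every nonzero holomorphic $1$-form $\alpha$. We take $\langle u,v\rangle=\langle u,v\rangle_\Lambda$ as the inner product on $V$.

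\subsection{Operators given by points and relations given by lines}

\begin{defn}
For $p\in P$, let $A_p$ be the self-adjoint operator on $V$ determined by
\[
\langle A_pu,v\rangle=\langle u,v\rangle_{E_p}.
\]
We write $\rho_p=\rank A_p$.
\end{defn}

The operator $A_p$ preserves $V^{1,0}$ and $V^{0,1}$. For $u,v\in V$ the class $T(u,v)$ is $G$-invariant. So, in the notation of Lemma \ref{lem: retraction},
\begin{equation}\label{eqn: local form}
\langle A_pu,v\rangle=\frac1{N^{k-1}}\int_CJu\cup\overline v.
\end{equation}
The following lemma collects the basic properties of these operators.

\begin{lem}\label{lem: basic properties}
Each $A_p$ is positive semidefinite, and $\rho_p\leq\mult(p)-2$. If $p\notin R$, then $A_p=0$. For every $l\in\calA$,
\begin{equation}\label{eqn: line relation}
\sum_{p\in R\cap l}A_p=\id_V.
\end{equation}
\end{lem}

\begin{proof}
The integral in \eqref{eqn: local form} is the Hodge inner product of $u|_C$ and $v|_C$, which is positive definite on $H^1(C,\CC)$. So $A_p$ is positive semidefinite, and $\rho_p$ is the rank of the restriction map $V\to H^1(C,\CC)$.

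The image of this map lies in the $\chi$-eigenspace of $G_p$. If $p\notin R$, this eigenspace is zero, since $\gamma_p$ acts trivially on $C$. If $p\in R$, it injects into the first cohomology of $E_p^\circ$ with coefficients in a nontrivial rank-one local system, and this has dimension $\mult(p)-2$.

Likewise $\gamma_l$ acts trivially on $f^{-1}(\widetilde l)$ and $\chi(\gamma_l)\neq1$, so $V$ restricts to zero on this curve. Hence $\langle u,v\rangle_{\widetilde l}=0$. Now \eqref{eqn: line relation} follows from the equality $\Lambda=\widetilde l+\sum_{p\in P\cap l}E_p$ in $H^2(Y,\CC)$.
\end{proof}

\subsection{The trace inequality}

The following proposition is the key step.

\begin{prop}\label{prop: trace inequality}
For every $p\in R$, we have
\[
(\tr A_p)^2+\tr(A_p^2)\leq\tr A_p.
\]
\end{prop}

\begin{proof}
Let $k$, $C$ and $\phi$ be as in Lemma \ref{lem: retraction}. Define a character $\psi$ of $G$ by
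\[
\psi(\gamma_l)=\begin{cases}
1 & l\in\calA_p,\\
\chi(\gamma_l) & l\notin\calA_p.
\end{cases}
\]
It is well defined because $p$ is resonant, and it is nontrivial because some line misses $p$. Let $W$ be the $\psi$-eigenspace of $H^{1,1}(X)$. Since $\psi\neq1$, the space $W$ is orthogonal to a $G$-invariant ample class. By the Hodge index theorem, the Hermitian form
\[
(w,w')=-\,w\cdot\overline{w'}
\]
is therefore positive definite on $W$. We shall apply the Cauchy--Schwarz inequality to two elements of $W$.

The first one is
\[
e=N\sum_{g\in G/G_p}\psi(g)\,gC.
\]
This makes sense since $\psi$ is trivial on $G_p$, and $g^*e=\psi(g)e$ for all $g\in G$. The curves $gC$ are pairwise disjoint, so
\begin{equation}\label{eqn: norm of e}
(e,e)=-f^*E_p\cdot f^*E_p=1.
\end{equation}
For any $w\in W$ we have $\int_{gC}w=\psi(g)\int_Cw$, and therefore
\begin{equation}\label{eqn: pairing with e}
(w,e)=-\frac1{N^{k-1}}\int_Cw.
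\end{equation}

To construct the second one, put $u^\flat=\phi^*(u|_C)\in H^1(X,\CC)$ for $u\in V$. This operation preserves Hodge types, and $u^\flat|_C=u|_C$. By Lemma \ref{lem: retraction}, $\gamma_l$ multiplies $u^\flat$ by $\chi(\gamma_l)$ if $l\in\calA_p$, and fixes $u^\flat$ otherwise. Consequently $T(u,u^\flat)\in W$ for every pure $u\in V$. Furthermore, Lemma \ref{lem: retraction} and \eqref{eqn: local form} give
\begin{equation}\label{eqn: pulled back classes}
T(u^\flat,v^\flat)=\Big(\int_CJu\cup\overline v\Big)\phi^*[\mathrm{pt}]
=\langle A_pu,v\rangle\,f^*(\Lambda-E_p).
\end{equation}

Choose an orthonormal basis $u_1,\dots,u_h$ of $V$ consisting of pure eigenvectors of $A_p$, with eigenvalues $a_1,\dots,a_h$. Put $w_i=T(u_i,u_i^\flat)\in W$. By \eqref{eqn: pairing with e} and \eqref{eqn: local form},
\[
(w_i,e)=-a_i.
\]
By \eqref{eqn: exchange} and \eqref{eqn: pulled back classes},
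\begin{align*}
(w_i,w_j)&=-\,T(u_i,u_i^\flat)\cdot T(u_j^\flat,u_j)
=T(u_i,u_j)\cdot T(u_j^\flat,u_i^\flat)\\
&=\langle A_pu_j,u_i\rangle\,\langle u_i,u_j\rangle_{\Lambda-E_p}
=\delta_{ij}\,a_i(1-a_i).
\end{align*}
Thus $w=w_1+\cdots+w_h$ satisfies
\[
(w,e)=-\tr A_p,\qquad(w,w)=\tr A_p-\tr(A_p^2).
\]
In view of \eqref{eqn: norm of e}, the proposition is the inequality $|(w,e)|^2\leq(w,w)(e,e)$.
\end{proof}

When $A_p\neq0$, the Cauchy--Schwarz inequality applied to its $\rho_p$ nonzero eigenvalues gives
\begin{equation}\label{eqn: rank and trace}
(\tr A_p)^2+\tr(A_p^2)\geq\frac{\rho_p+1}{\rho_p}(\tr A_p)^2.
\end{equation}

\begin{cor}\label{cor: trace bound}
For every $p\in R$, we have
\[
\tr A_p\leq\frac{\rho_p}{\rho_p+1}\leq\frac{\mult(p)-2}{\mult(p)-1}.
\]
\end{cor}

\begin{proof}
We may assume $A_p\neq0$, so that $\tr A_p>0$. The first inequality follows by combining \eqref{eqn: rank and trace} with Proposition \ref{prop: trace inequality} and dividing by $\tr A_p$. The second follows from Lemma \ref{lem: basic properties}.
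\end{proof}

\section{Proof of Theorem \ref{thm: main}}\label{section: proof of main theorem}

We now add up the local estimates along $l_0$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Corollary \ref{cor: reduction}, we may assume that $\chi$ is a complex character of finite order. Take the trace of \eqref{eqn: line relation} for $l=l_0$. By Lemma \ref{lem: eigenspace} and Corollary \ref{cor: trace bound},
\[
h^1(\chi)=\dim V=\sum_{p\in R_0}\tr A_p\leq\sum_{p\in R_0}\frac{\mult(p)-2}{\mult(p)-1}.
\]
The last sum is zero if $R_0$ is empty, and is strictly less than $\#R_0$ otherwise. Since $h^1(\chi)$ is an integer, the second assertion follows.
\end{proof}

\begin{ex}\label{example: sharp}
Let $\zeta$ be a primitive cube root of unity. The table below lists three arrangements with a constant complex monodromy map. In each of them $l_0$ may be any line. The values of $h_1$ are well known; see for instance \cite{PS}.
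\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c|c}
\calA & \#\calA & m & R_0 & \text{bound \eqref{eqn: CDO}} & \text{bound \eqref{eqn: main}} & h_1\\
\hline
A_3 & 6 & \zeta & 2\text{ triple points} & 2 & 2\cdot\frac12 & 1\\
\text{Hesse} & 12 & \sqrt{-1} & 3\text{ quadruple points} & 6 & 3\cdot\frac23 & 2\\
\text{Ceva} & 9 & \zeta & 4\text{ triple points} & 4 & 4\cdot\frac12 & 2
\end{array}
\]
Here the Hesse arrangement is the union of the four singular members of the pencil spanned by $x^3+y^3+z^3$ and $xyz$, and the Ceva arrangement is defined by $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$. Neither of these two is real. In all three cases \eqref{eqn: main} is an equality.
\end{ex}

\begin{ex}\label{example: icosahedral}
Consider the rotation axes of a regular icosahedron. Let $\calA$ consist of the six lines of $\CC\PP^2$ polar to the axes of order $5$ and the ten lines polar to the axes of order $3$. This is the icosidodecahedral arrangement of \cite{Yos20}. The six lines are in general position, and their $15$ intersection points are the axes of order $2$. Each of the ten lines passes through three of these points, and so meets the six lines nowhere else.

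Let $\KK=\CC$, and put $m=-1$ on the six lines and $m=1$ on the other ten. If $l_0$ is one of the six, then $R_0$ consists of five quadruple points.

Blow up the $15$ points, and let $Z$ be the double cover branched along the strict transforms of the six lines. It is a K3 surface, and the anti-invariant part of $H^{1,1}(Z)$ has dimension $20-16=4$. The strict transform of each of the ten lines misses the branch locus, so its preimage splits as $D^++D^-$. The ten anti-invariant classes $D^+-D^-$ then satisfy at least six independent linear relations. By the Gysin sequence, each relation is the residue of an anti-invariant class in the first cohomology of the preimage of $M$. Hence
\[
h_1(M,\LL)\geq6>\#R_0.
\]
So both conclusions of Theorem \ref{thm: main} can fail when some lines have trivial monodromy.
\end{ex}

\section{The case of arrangements with many resonant points}\label{section: many points}

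In this section we use all the lines at once. We keep the setting of \S\ref{section: trace} and put $h=\dim V$. The expression estimated in Proposition \ref{prop: trace inequality} has a simple sum over all resonant points.

\begin{lem}\label{lem: global identity}
We have
\[
\sum_{p\in R}\big((\tr A_p)^2+\tr(A_p^2)\big)=h(h+1).
\]
\end{lem}

\begin{proof}
For $u,v\in V$, the class $T(u,v)$ lies in $H^2(X,\CC)^G=f^*H^2(Y,\CC)$. Comparing intersection numbers with the basis formed by $f^*\Lambda$ and the $f^*E_p$, we get
\begin{equation}\label{eqn: expansion}
T(u,v)=f^*\Big(\langle u,v\rangle\Lambda-\sum_{p\in R}\langle A_pu,v\rangle E_p\Big).
\end{equation}
Let $u_1,\dots,u_h$ be an orthonormal basis of $V$. By \eqref{eqn: expansion},
\begin{align*}
\sum_{i,j}T(u_i,u_i)\cdot T(u_j,u_j)&=h^2-\sum_{p\in R}(\tr A_p)^2,\\
\sum_{i,j}T(u_i,u_j)\cdot T(u_j,u_i)&=h-\sum_{p\in R}\tr(A_p^2).
\end{align*}
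The two left-hand sides add up to zero by \eqref{eqn: exchange}.
\end{proof}

\begin{cor}\label{cor: weighted inequality}
For any real numbers $\lambda_l$ $(l\in\calA)$, we have
\[
\frac h{h+1}\Big(\sum_{l\in\calA}\lambda_l\Big)^2\leq
\sum_{p\in R}\frac{\rho_p}{\rho_p+1}\Big(\sum_{l\in\calA_p}\lambda_l\Big)^2.
\]
\end{cor}

\begin{proof}
We may assume $h>0$. Put $\lambda_p=\sum_{l\in\calA_p}\lambda_l$. Taking traces in \eqref{eqn: line relation} gives $h\sum_l\lambda_l=\sum_{p\in R}\lambda_p\tr A_p$. Hence
\[
h^2\Big(\sum_l\lambda_l\Big)^2\leq
\Big(\sum_{\rho_p>0}\frac{\rho_p+1}{\rho_p}(\tr A_p)^2\Big)
\Big(\sum_{\rho_p>0}\frac{\rho_p}{\rho_p+1}\lambda_p^2\Big).
\]
The first factor on the right is at most $h(h+1)$, by \eqref{eqn: rank and trace} and Lemma \ref{lem: global identity}.
\end{proof}

\begin{rmk}
If we only use $\rho_p\leq h$, then for constant monodromy Corollary \ref{cor: weighted inequality} becomes the vanishing criterion of Xie, Yu and Zheng \cite[Theorem 1.5]{XYZ}. The idea of combining such a criterion with the following inequality is also theirs.
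\end{rmk}

Let $n=\#\calA$, and let $t_k$ be the number of points of multiplicity $k$.

\begin{lem}[{Hirzebruch \cite[inequality (9)]{Hir86}}]\label{lem: Hirzebruch}
If $t_n=t_{n-1}=t_{n-2}=0$, then
\[
t_2+\frac34t_3\geq n+\sum_{k\geq5}(2k-9)t_k.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm: seven}]
By Corollary \ref{cor: reduction} and Lemma \ref{lem: eigenspace}, we have to show that $h\leq7$.

Suppose first that some point $q$ has multiplicity at least $n-2$. Choose $l_0\in\calA$ not passing through $q$. A point of multiplicity at least $3$ on $l_0$ lies on at most one line of $\calA_q$, so it lies on a second line outside $\calA_q$. There is at most one such line. Hence $\#R_0\leq1$, and $h=0$ by Theorem \ref{thm: main}.

So we may assume that Lemma \ref{lem: Hirzebruch} applies. Suppose that $h\geq8$, and take all $\lambda_l=1$ in Corollary \ref{cor: weighted inequality}. Since $\rho_p\leq\min(h,\mult(p)-2)$ and $(h+1)/h\leq9/8$, we obtain
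\[
n^2\leq\sum_{k\geq2}\min\Big(1,\frac{9(k-2)}{8(k-1)}\Big)k^2t_k.
\]
Subtracting the identity $n(n-1)=\sum_{k\geq2}k(k-1)t_k$ gives
\begin{equation}\label{eqn: count}
n\leq\sum_{k\geq2}c_kt_k,\qquad
c_k=\min\Big(k,\frac{k(k-4)(k+2)}{8(k-1)}\Big).
\end{equation}
The first coefficients are
\[
c_2=-2,\quad c_3=-\frac{15}{16},\quad c_4=0,\quad
c_5=\frac{35}{32},\quad c_6=\frac{12}5,\quad c_7=\frac{63}{16}.
\]
For $k\geq8$ we have $c_k\leq k\leq\frac54(2k-9)$. Thus $c_k\leq\frac54(2k-9)$ for all $k\geq5$, and Lemma \ref{lem: Hirzebruch} yields
\[
\sum_{k\geq2}c_kt_k\leq\frac54\Big(-t_2-\frac34t_3+\sum_{k\geq5}(2k-9)t_k\Big)\leq-\frac54n.
\]
This contradicts \eqref{eqn: count}.
\end{proof}

\begin{rmk}\label{rmk: large characteristic}
Fix $\calA$. The number $h^1(\chi)$ is computed from ranks of matrices over the ring $\ZZ[H_1(M,\ZZ)]$. So the characters which are nontrivial on all $\gamma_l$ and violate one of our two bounds form a constructible subset of the spectrum of this ring. Its image in $\operatorname{Spec}\ZZ$ is constructible by Chevalley's theorem, and we have shown that it misses the generic point. Hence Theorems \ref{thm: main} and \ref{thm: seven} hold for $\calA$, with no assumption on the order of $\LL$, in all but finitely many characteristics.
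\end{rmk}

\end{document}
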